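\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\MI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\Hex}{\mathrm{Hex}}
\newcommand{\diag}{\mathrm{diag}}

\title[Suboptimality of lattice rules]
{The suboptimality of lattice rules for integration of multivariate smooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lattice rules integrate periodic functions of mixed smoothness $s$ with an error
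that is optimal up to logarithmic factors. We prove logarithmic losses from
dimension three on. For $d\ge3$, the root mean square error of every randomized
lattice rule exceeds the optimal order $n^{-s-1/2}$ by a power of $\log n$,
however the number of points, the lattice and the shift are drawn. For $d=3$ and
almost all $N$, the worst case error of every lattice rule with $N$ points
exceeds the optimal order $N^{-s}\log N$ by a power of $\log N$. The proof is a
self-contained and effective entropy argument, modelled on measure rigidity for
diagonal flows. Using measure rigidity itself, we also show that, in every
dimension $d\ge3$, at most $n^{o(1)}$ numbers $N\le n$ admit a lattice rule of
optimal order.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about lattice rules for the integral
\[
I(f)\,=\,\int_{[0,1]^d}f(x)\,{\rm d}x
\]
of a $1$-periodic function $f$. Such a rule is given by a lattice
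$\La\subset\Z^d$ of finite index $N$ and a shift $v\in\R^d$. It has the form
\begin{equation}\label{eq:rule}
Q_{\La,v}(f)\,=\,\frac1N\sum_{x\in\La^*/\Z^d}f(x+v),
\end{equation}
where $\La^*=\{x\in\R^d\colon\langle k,x\rangle\in\Z\text{ for all }k\in\La\}$.
All ranks are allowed. Korobov's rules with the nodes $jz/N$, $0\le j<N$,
correspond to $\La=\{k\colon\langle k,z\rangle\equiv0\bmod N\}$.
A \emph{randomized lattice rule} is a method $M=Q_{\La,v}$ in which the pair
$(\La,v)$, and hence $N$, is random with an arbitrary distribution.

Put $\Pi(k)=\prod_{a=1}^d\max\{1,|k_a|\}$. The periodic Sobolev space
${\bf H}^s$ of mixed smoothness $s>0$ is defined by the norm
\[
\|f\|_{{\bf H}^s}^2\,=\,\sum_{k\in\Z^d}\Pi(k)^{2s}\,|\widehat f(k)|^2,
\]
and the error of a randomized method is
\[
\Delta(M,{\bf H}^s)\,=\,\sup_{\|f\|_{{\bf H}^s}\le1}
\bigl(\E|I(f)-M(f)|^2\bigr)^{1/2}.
\]
We take the supremum over trigonometric polynomials only, so that all function
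values are defined.

Ullrich~\cite{Ul17} proved that the optimal order of this error, for $n$
function values on average, is $n^{-s-1/2}$ in every dimension, without any
logarithm. It is attained by the method of Krieg and Novak~\cite{KN17}, a
randomization of Frolov's cubature formula~\cite{Fr76}. That method is not of the
form~\eqref{eq:rule}. Its nodes come from an algebraic lattice that does not
contain $\Z^d$, and the integrand must first be transformed to have compact
support. The rules~\eqref{eq:rule} are simpler and far more widely used, so one
would like to attain the optimal order with them. Our first result says that this
is impossible.

\begin{thm}\label{thm:ran}
For every $s>0$ there are $\gamma>0$ and $n_0$ with the following property.
If $d\ge3$ and $n\ge n_0$, then every randomized lattice rule $M$ with
$\E N\le n$ satisfies
\[
\Delta(M,{\bf H}^s)\,\ge\,n^{-s-1/2}\,(\log n)^{\gamma}.
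\]
\end{thm}

We deduce this from a lower bound for individual lattices, which also applies to
the older, deterministic form of the question. For $s>1/2$ let $e^{\rm lat}_N$ be
the smallest worst case error on the unit ball of ${\bf H}^s$ among all lattice
rules with exactly $N$ points. For arbitrary cubature formulas the optimal order
is $N^{-s}(\log N)^{(d-1)/2}$, see~\cite[Chapter~8]{DTU18}. We also consider the
\emph{Zaremba index}
\[
\rho(\La)\,=\,\min\{\Pi(k)\colon k\in\La\setminus\{0\}\}.
\]
We say that a statement holds for \emph{almost all} $N$ if it has only
$O(n\,2^{-\sqrt{\log n}})$ exceptions $N\le n$. It then also holds for all primes
outside a set of relative density zero.

\begin{thm}\label{thm:det}
\begin{enumerate}
\item[(a)] Let $d=3$ and $s>1/2$. There is $\gamma>0$ such that, for almost all $N$,
\[
e^{\rm lat}_N\,\ge\,N^{-s}(\log N)^{1+\gamma}.
\]
\item[(b)] Let $d\ge3$ and $\gamma_0=10^{-5}$. For almost all $N$, every lattice
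$\La\subset\Z^d$ of index $N$ satisfies $\rho(\La)\le N(\log N)^{-\gamma_0}$.
For these $N$ and all $s>1/2$ we have
$e^{\rm lat}_N\ge N^{-s}(\log N)^{\gamma_0s}$.
\end{enumerate}
\end{thm}

By (b), the exponent of the logarithm has to grow linearly with the smoothness,
whereas it does not depend on $s$ for Frolov's formula. The next result has no
rate, but it covers all dimensions $d\ge3$ and all $s>1/2$, and its exceptional
set is much smaller.

\begin{thm}\label{thm:soft}
Let $d\ge3$, $s>1/2$ and $C>0$. The number of $N\le n$ with
$e^{\rm lat}_N\le C\,N^{-s}(\log N)^{(d-1)/2}$ is at most $n^{o(1)}$.
\end{thm}

Lattice rules go back to Korobov~\cite{Ko59}, see~\cite{Nu26,SJ94} for
introductions. Bakhvalov~\cite{Ba59} showed that
$e^{\rm lat}_N\lesssim N^{-s}(\log N)^{s(d-1)}$ for prime $N$. For $d=2$, the
Fibonacci rules have the optimal order. So has the rule with $z=(1,a)$ whenever
the reduced fraction $a/N$ has bounded partial quotients, and Bourgain and
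Kontorovich~\cite{BK14} proved that such an $a$ exists for a set of $N$ of density
one. Theorems~\ref{thm:det} and~\ref{thm:soft} show that the situation is reversed
for $d\ge3$. To our knowledge, no earlier lower bound for $e^{\rm lat}_N$ was of
larger order than the one for arbitrary cubature formulas.

Lattice rules with a random number of points were introduced by
Bakhvalov~\cite{Ba62}. Kritzer, Kuo, Nuyens and Ullrich~\cite{KKNU19} proved the
bound $n^{-s-1/2+\varepsilon}$ with constants that are independent of $d$ in
suitably weighted spaces, see also~\cite{KNW23}. They also showed that their
method loses a factor $\sqrt{\log n}$. This loss is caused by the restriction to
prime $N$ and occurs already for $d=1$. Theorem~\ref{thm:ran} needs no such
restriction.

The idea of our proof is as follows. A good lattice has a basis adapted to each
dyadic box of volume about $N$, and the changes of basis between these boxes
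nearly determine $N$. If many $N$ admit a good lattice, the changes of basis must
therefore carry entropy. For $d=3$ there is exactly enough entropy to force one of
two alternatives: two non-commuting shears both contribute to it, or a single
shear contributes almost the maximal amount. In both cases the distribution of
the lattice is nearly invariant under a shear, and this produces too many vectors
$k$ with small $\Pi(k)$.

The treatment of the first alternative is a quantitative form of the high entropy
method of Einsiedler and Katok~\cite{EK03}. We analyze entropy digit by digit, as
in~\cite{HS12}. Effective rigidity results with logarithmic rates were obtained
for the circle in~\cite{BLMV09}. Theorems~\ref{thm:ran} and~\ref{thm:det} use no
result from these papers. Theorem~\ref{thm:soft} rests on the theorem of
Einsiedler, Katok and Lindenstrauss~\cite{EKL06}, and follows the strategy by
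which it was applied to families of compact orbits in~\cite{ELMV09}.

\medskip
{\bf Notation.} All logarithms and entropies are binary. We write $x\lesssim y$
or $x=O(y)$ for bounds with constants that depend only on fixed parameters such as
$d$, $s$ and $\alpha$. Exponents in expressions $m^{O(1)}$ are absolute in
Sections~\ref{sec:pre} and~\ref{sec:main}. For $p\in\R^d$ we put
$D_p=\diag(2^{p_1},\dots,2^{p_d})$. A basis of a lattice is written as the matrix
whose columns are the basis vectors.

\section{Preliminaries}\label{sec:pre}

We first express the error in terms of the lattice. Then we collect some facts on
entropy and introduce the changes of basis to which they will be applied.

\subsection{The error of a lattice rule}

For $f(x)=e^{2\pi i\langle k,x\rangle}$ with $k\ne0$, the number
$|I(f)-Q_{\La,v}(f)|$ equals $1$ if $k\in\La$, and $0$ otherwise. Hence the squared
worst case error of $Q_{\La,v}$ is $\sum_{k\in\La\setminus\{0\}}\Pi(k)^{-2s}$. With
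\[
R_\alpha(\La)\,:=\sum_{k\in\La\setminus\{0\},\ \Pi(k)\le N}
\Bigl(\frac N{\Pi(k)}\Bigr)^{\alpha},
\]
which increases with $\alpha$, we obtain
\begin{equation}\label{eq:wce}
e^{\rm lat}_N\,\ge\,\min_\La\,
\max\bigl\{N^{-s}R_{2s}(\La)^{1/2},\ \rho(\La)^{-s}\bigr\}.
\end{equation}
The same functions show that a randomized lattice rule satisfies
\begin{equation}\label{eq:prob}
\P(k\in\La)\,\le\,\Pi(k)^{2s}\,\Delta(M,{\bf H}^s)^2\qquad\text{for all }k\ne0.
\end{equation}

\subsection{Entropy}

We denote Shannon entropy by $H$ and mutual information by $\MI$. Besides the
chain rule, we use Pinsker's inequality in two forms.
\begin{itemize}
\item The conditional laws of $X$ given $Y$ and given $(Y,Y')$ have expected total
variation distance $\lesssim\MI(X;Y'\mid Y)^{1/2}$.
\item A law on $2^w$ points with entropy $w-\Phi$ has total variation distance
$\lesssim\sqrt\Phi$ from the uniform law.
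\end{itemize}
We also use that a bit with mean $t$ has entropy at most $\sqrt{4t(1-t)}$.

For probability measures $G,G'$ on $\R$, let $\cD(G,G')$ be the supremum of
$|\int\varphi\,{\rm d}G-\int\varphi\,{\rm d}G'|$ over all $1$-Lipschitz functions
$\varphi$ with $|\varphi|\le1$. This metric is bounded, invariant under
translations, and at most a constant times the total variation distance. The
translate of $G$ by $\tau$ is denoted by $G+\tau$.

From now on, $m$ is a large integer. We write $x\preceq y$ for $x\le y+O(\log m)$,
and $x\approx y$ for $x\preceq y\preceq x$. A random variable $X$ \emph{almost
determines} $X'$ if each value of $X$ is compatible with only $m^{O(1)}$ values of
$X'$. In this case $H(X'\mid X)\approx0$. A number or a matrix is \emph{moderate}
if its entries are bounded in modulus by $m^{O(1)}$.

\subsection{Bases adapted to boxes}

Let $d=3$. We call $\La$ \emph{regular} if $2^{m-1}<N\le2^m$ and
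$\rho(\La)\ge N/m^3$. The elements of
\[
\cS\,=\,\{p\in\Z^3\colon\ p_1,p_2,p_3\ge0,\ \ p_1+p_2+p_3=m\}
\]
are called \emph{layers}.

\begin{lem}\label{lem:basis}
For every layer $p$, a regular lattice has a basis $g_p$ such that $D_p^{-1}g_p$
and its inverse are moderate.
\end{lem}

\begin{proof}
Some coordinate of $p$ is at least $m/3$. Hence a vector $k$ with
$|k_a|\le m^{-4}2^{p_a}$ for all $a$ satisfies $\Pi(k)\le m^{-4}2^m<N/m^3$. The
lattice $D_p^{-1}\La$, whose covolume lies in $(1/2,1]$, therefore has no nonzero
vector shorter than $m^{-4}$. By Minkowski's second theorem it has a moderate
basis, and the inverse is moderate by Cramer's rule.
\end{proof}

We fix such bases for all regular lattices. For a nonempty set $V\subset\cS$ define
\[
\Gamma(V)\,=\,(g_p^{-1}g_q)_{p,q\in V},
\]
a family of unimodular integer matrices, and the \emph{hull}
\[
[V]\,=\,\Bigl\{q\in\cS\colon\ q_a-q_b\ge\min_{p\in V}(p_a-p_b)
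\text{ for all }a\ne b\Bigr\}.
\]
Thus the hull is described by six minima.

\begin{lem}\label{lem:compare}
Let $\La,\La'$ be regular, $p\in V$, $q\in\cS$ and $h=g'_pg_p^{-1}$. Consider the
condition
\begin{equation}\label{eq:close}
|h_{ab}|\,\le\,m^{O(1)}\,2^{q_a-q_b}\qquad\text{for all }a,b.
\end{equation}
\begin{enumerate}
\item[(i)] If $\Gamma(V)=\Gamma'(V)$, then $h$ does not depend on $p\in V$,
and~\eqref{eq:close} holds for all $q\in[V]$.
\item[(ii)] If~\eqref{eq:close} holds, then $(g'_p)^{-1}g'_q=g_p^{-1}g_q\,r$ with a
moderate integer matrix $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition~\eqref{eq:close} says that $D_q^{-1}hD_q$ is moderate. In (i) we have
$h=g'_qg_q^{-1}$ for all $q\in V$. Lemma~\ref{lem:basis} gives~\eqref{eq:close} on
$V$, and hence on $[V]$. In (ii) take $r=(hg_q)^{-1}g'_q$. This is a unimodular
integer matrix, because $hg_q$ and $g'_q$ are bases of $\La'$. Its inverse
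$\bigl((g'_q)^{-1}D_q\bigr)(D_q^{-1}hD_q)(D_q^{-1}g_q)$ is moderate, and so is $r$.
\end{proof}

For a random regular lattice and sets $V,W$ of $O(1)$ layers we put
\[
F(W\mid V)\,=\,H\bigl(\Gamma(V\cup W)\mid\Gamma(V)\bigr).
\]
This quantity obeys the chain rule. Moreover,
\begin{equation}\label{eq:F}
\begin{aligned}
F(W\mid V)&\approx0 &&\text{if }W\subset[V],\\
F(W\mid V')&\preceq F(W\mid V) &&\text{if }V\subset[V'].
\end{aligned}
\end{equation}
The first line follows from Lemma~\ref{lem:compare}. The second follows from the
first, since $\Gamma(V'\cup V)$ and $\Gamma(V\cup W)$ together determine
$\Gamma(V'\cup W)$.

\section{The general lower bound}\label{sec:main}

Theorems~\ref{thm:ran} and~\ref{thm:det} are consequences of the following
statement about lattices in $\Z^3$.

\begin{thm}\label{thm:core}
Let $1<\alpha\le2$ and $\kappa=(\alpha-1)^2/20000$. For large $m$, fewer than
$2^{m-m^{3/4}}$ integers $N\in(2^{m-1},2^m]$ are the index of a lattice
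$\La\subset\Z^3$ with
\begin{equation}\label{eq:good}
R_\alpha(\La)\,\le\,m^{2+\kappa}.
\end{equation}
\end{thm}

Suppose that this fails for arbitrarily large $m$. For each of the integers in
question choose one lattice with~\eqref{eq:good}, and let $\La$ be uniformly
distributed on the chosen lattices. Then $\La$ is regular and
\begin{equation}\label{eq:HN}
H(N)\,\ge\,m-m^{3/4}.
\end{equation}
We derive a contradiction in four steps.

\subsection{Triangles and local coordinates}\label{subsec:coord}

Put $\ell=6\lceil m^{1/4}\rceil$ and
\[
v_1=\tfrac13(-2,1,1),\qquad v_2=\tfrac13(1,-2,1),\qquad v_3=\tfrac13(1,1,-2).
\]
The letter $B$ denotes a multiple of $3\ell$ in $[\sqrt m,3\sqrt m]$. A quantity is
\emph{negligible} if it is $O(2^{-\varepsilon\sqrt m})$ for some absolute
$\varepsilon>0$. It remains so after multiplication by $2^{O(\ell)}$.

For a permutation $(a,b,c)$ of $(1,2,3)$ and a layer $o$, we call
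\[
T\,=\,\{o,\ o-Bv_a,\ o+Bv_c\}
\]
a \emph{triangle} of size $B$ with \emph{walls} $ab$, $bc$ and $ca$. The wall $ab$
is the side on which $q_a-q_b$ is minimal, and $o$ is the corner between the walls
$ab$ and $bc$. A cyclic permutation of $(a,b,c)$ describes the same triangle from
another corner. We define
\[
A(T,ab)\,=\,F(\{o-\ell v_b\}\mid T).
\]
The added layer lowers the minimum of $q_a-q_b$ by $\ell$ and leaves the other
five minima unchanged. By~\eqref{eq:F}, any other layer with this property gives
the same value up to $O(\log m)$.

Now let $(a,b,c)=(1,2,3)$ and $Z=\Gamma(T)$. For each value of $Z$ fix a reference
lattice $\La^0$ with this value, and put $h=D_o^{-1}g_o(g^0_o)^{-1}D_o$. By
Lemma~\ref{lem:compare}(i), $h$ is moderate and its entries below the diagonal are
at most $m^{O(1)}2^{-B}$. Since $|\det h|\ge1/2$, the matrix
$\Theta=\diag(h_{11},h_{22},h_{33})$ has a moderate inverse. Hence
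\begin{equation}\label{eq:form}
D_o^{-1}\La=\Theta\,\bigl(u(\xi,\eta,\zeta)+E\bigr)\,D_o^{-1}\La^0,\qquad
u(\xi,\eta,\zeta)=\begin{pmatrix}1&\xi&\zeta\\0&1&\eta\\0&0&1\end{pmatrix},
\end{equation}
with a negligible matrix $E$ and the moderate numbers
\[
\xi=h_{12}/h_{11},\qquad\eta=h_{23}/h_{22},\qquad\zeta=h_{13}/h_{11}.
\]
We also write $\xi_{12}=\xi$ and $\xi_{23}=\eta$, and define $\xi_{31}$ by a cyclic
permutation. The variable $\xi_{ab}$ is the same at both corners of the wall $ab$,
because $g_q(g_q^0)^{-1}$ and $q_a-q_b$ are.

Let $\omega$ be uniformly distributed in $[0,1]$ and independent of everything
else. We describe digits by $[x]_i=\lfloor2^i(x+\omega)\rfloor$, and we put
\[
\sP=\bigl([\xi]_{3\ell},[\zeta]_{3\ell}\bigr),\qquad
\sL=\bigl([\eta]_{3\ell},[\zeta-\xi\eta]_{3\ell}\bigr).
\]
These are discretizations of the point $(\xi,\zeta)$ and of the line with slope
$\eta$ through it.

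\begin{lem}\label{lem:digits}
Fix $\omega$ and $Z$. In each column of the table, $\Gamma(T\cup\{q\})$ and the
variable below $q$ almost determine each other.
\[
\begin{array}{c|cccc}
q&\ o-\ell v_2\ &\ o+\ell v_2\ &\ o+3\ell v_1\ &\ o-3\ell v_3\ \\ \hline
&[\xi]_\ell&[\eta]_\ell&\sP&\sL
\end{array}
\]
In particular, $A(T,ab)\approx H([\xi_{ab}]_\ell\mid Z)\preceq\ell$ for each wall
$ab$ of $T$.
\end{lem}

\begin{proof}
Take two lattices with the same $Z$. The matrix $h'h^{-1}=D_o^{-1}g'_og_o^{-1}D_o$
is moderate, and negligible below the diagonal. Up to negligible errors and
moderate factors with moderate inverses, its entries at $(1,2)$, $(2,3)$ and
$(1,3)$ are $\xi'-\xi$, $\eta'-\eta$ and
\[
(\zeta'-\zeta)-\eta(\xi'-\xi)
\,=\,(\zeta'-\xi'\eta')-(\zeta-\xi\eta)+\xi'(\eta'-\eta).
\]
For the four layers $q$, condition~\eqref{eq:close} requires these three entries to
be at most $m^{O(1)}$ times
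\[
(2^{-\ell},2^{\ell},1),\quad(2^{\ell},2^{-\ell},1),\quad
(2^{-3\ell},1,2^{-3\ell}),\quad(1,2^{-3\ell},2^{-3\ell}),
\]
respectively, and it holds automatically for the other entries. The two parts of
Lemma~\ref{lem:compare} now give the two directions.
\end{proof}

\subsection{The entropy of the walls}

Let $m_1=\lceil10\sqrt m\rceil$, and let $\cS'$ be the set of layers all of whose
coordinates are at least $m_1$. Denote by $A_{ab}(B)$ the average of $A(T,ab)$ over
the triangles $T=\{o,o-Bv_a,o+Bv_c\}$ with $o\in\cS'$. Since $A(T,ab)\lesssim\ell$,
a translation of $\cS'$ by $O(\sqrt m)$ changes this average only by $O(1)$. All
layers used below have coordinates at least $\sqrt m$.

The constant $2$ in the next lemma is exactly what will be needed.

\begin{lem}\label{lem:sum}
For every $B$ we have $\sum_{a\ne b}A_{ab}(B)\succeq2\ell$.
\end{lem}

\begin{proof}
Let $\Hex(p)=\{p,\ p\pm Bv_1,\ p\pm Bv_2,\ p\pm Bv_3\}$. This set contains the
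triangle $T_{ab}(p)=\{p,\,p+Bv_a,\,p-Bv_b\}$, which has the wall $ab$ and the same
minimum of $q_a-q_b$. The translation by $\ell v_a$ lowers the minima of $q_a-q_b$
and $q_a-q_c$ by $\ell$, and it lowers no other minimum. So~\eqref{eq:F} gives
\begin{equation}\label{eq:step}
F\bigl(\Hex(p+\ell v_a)\mid\Hex(p)\bigr)\,\preceq\,f_a(p),
\end{equation}
where $f_a(p)=A(T_{ab}(p),ab)+A(T_{ac}(p),ac)$.

For $p\in\cS'$ let $L_a(p)=\{p+3jv_a\colon j=0,1,\dots\}\cap\cS'$. We claim that
\begin{equation}\label{eq:row}
H(\text{row $a$ of $g_p$})\,\le\,\frac3\ell\sum_{q\in L_a(p)}f_a(q)
\,+\,O(m^{3/4}\log m).
\end{equation}
Start at $p+3j_0v_a$, where $0\le j_0<\ell/3$, and take steps $\ell v_a$ until a
layer $p'\notin\cS'$ is reached. Then $p'_a<m_1$, so row $a$ of the integer matrix
$g_{p'}$ has entropy $O(\sqrt m)$. The changes of basis between $p$ and the first
hexagon have entries $2^{O(\sqrt m)}$, and thus entropy $O(\sqrt m)$ as well. Row
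$a$ of $g_p$ is determined by row $a$ of $g_{p'}$ and by $g_{p'}^{-1}g_p$. We add
up~\eqref{eq:step} over the $O(m/\ell)$ steps and average over $j_0$. This
proves~\eqref{eq:row}.

Now let $p\in\cS'$ with $p_c=m_1$. Then row $c$ of $g_p$ has entropy $O(\sqrt m)$.
Since $N=|\det g_p|$, we obtain from~\eqref{eq:HN} that
\[
m\,\le\,\frac3\ell\,\sum_{a\ne c}\,\sum_{q\in L_a(p)}f_a(q)\,+\,O(m^{3/4}\log m).
\]
We sum this over all $3m-O(\sqrt m)$ such pairs $(p,c)$. For fixed $a$, a step
$-3v_a$ lowers each of the two other coordinates by one. Hence every $q\in\cS'$
occurs exactly once, except for the $O(m)$ layers in which these two coordinates
are equal, which occur twice. As $|\cS'|\le m^2/2$, it follows that
\[
3m^2\,\le\,\frac3\ell\cdot\frac{m^2}2\sum_{a\ne b}A_{ab}(B)\,+\,O(m^{7/4}\log m).
\]
This is the assertion.
\end{proof}

For a random triangle $T$ that is independent of $\La$ we put $W=(T,\omega,Z)$.

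\begin{lem}\label{lem:indep}
There is $B\le2\sqrt m$ with the following property. Let
$T=\{o,o-Bv_1,o+Bv_3\}$, where $o$ is uniform on a translate of $\cS'$ by at most
$3\sqrt m$. Then
\[
\MI([\eta]_\ell;\sP\mid W)+\MI([\xi]_\ell;\sL\mid W)\,\lesssim\,\log m.
\]
The same holds after any permutation of the coordinates.
\end{lem}

\begin{proof}
Fix $T$ and $\omega$. Let $T'$ be the triangle of size $B+3\ell$ with the same
orientation and the corner $o+3\ell v_1$ in place of $o$. Then $T\subset[T']$. The
layer $o+\ell v_2$ lowers the minimum of $q_2-q_3$ on $T'$ by $\ell$ and changes no
other minimum. Lemma~\ref{lem:digits} and~\eqref{eq:F} yield
\[
H([\eta]_\ell\mid Z,\sP)\,\succeq\,H\bigl([\eta]_\ell\mid\Gamma(T\cup T')\bigr)
\,\approx\,F(\{o+\ell v_2\}\mid T\cup T')\,\approx\,A(T',23).
\]
By averaging we get
\[
0\,\le\,\MI([\eta]_\ell;\sP\mid W)\,\preceq\,A_{23}(B)-A_{23}(B+3\ell).
\]
In the same way, the triangle with corner $o-3\ell v_3$ gives
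\[
0\,\le\,\MI([\xi]_\ell;\sL\mid W)\,\preceq\,A_{12}(B)-A_{12}(B+3\ell).
\]
In particular, all six differences $A_{ab}(B)-A_{ab}(B+3\ell)$ are $\succeq0$. Their
sum over all $a\ne b$ and all $B\le2\sqrt m$ telescopes and is $O(\ell)$. There are
$\gtrsim\ell$ such values of $B$. For one of them, all six differences are
therefore $O(\log m)$.
\end{proof}

\subsection{Translation invariance and short vectors}\label{subsec:short}

For a layer $q$ and a sufficiently large absolute constant $C_0$ let
\[
\beta(q)\,=\,\max\bigl\{N/\Pi(k)\colon\ k\in\La\setminus\{0\},\
|k_a|\le m^{C_0}2^{q_a}\text{ for all }a\bigr\}.
\]
Since $\Pi(k)\ge N/m^3$, each $k$ is admitted for only $O(\log^2m)$ layers. If $q$ is
independent of $\La$ and uniform on a set of $\gtrsim m^2$ layers,
then~\eqref{eq:good} implies
\begin{equation}\label{eq:tail}
\P(\beta(q)\ge\lambda)\,\lesssim\,m^{2\kappa}\lambda^{-\alpha}
\qquad\text{for all }\lambda>0.
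\end{equation}

Suppose now that we have a representation of the form~\eqref{eq:form} at some layer
$o$. Let $0\le i,j\le\ell$ be integers and let $\bar\xi,\bar\eta$ be real numbers
such that
\[
\tilde\xi=2^i(\xi-\bar\xi)\in[0,1),\qquad\tilde\eta=2^j(\eta-\bar\eta)\in[0,1).
\]
With $U=2^{i+j}(\zeta-\bar\eta\xi)$ and $J=\diag(2^{i+j},2^j,1)$ we have
\[
u(\xi,\eta,\zeta)\,=\,J^{-1}\,u(\tilde\xi,\tilde\eta,U)\,J\,
u(\bar\xi,\bar\eta,\bar\xi\bar\eta).
\]
Let $\cL$ be the multiple of $J\,u(\bar\xi,\bar\eta,\bar\xi\bar\eta)D_o^{-1}\La^0$
that has covolume one. Then
\[
\La\,=\,\Theta'\bigl(u(\tilde\xi,\tilde\eta,U)+E'\bigr)\cL,
\]
where $E'$ is negligible, $|U|\le2^{O(\ell)}$, and $\Theta'$ is diagonal with
$|\det\Theta'|=(1+o(1))N$. Moreover, $D_q^{-1}\Theta'$ and its inverse are moderate,
where the layer $q$ is obtained by adding to $o$ a rounding of
$\frac{i+2j}3(1,1,1)-(i+j,j,0)$.

Let $m\ge X_1\ge X_2\ge X_3\ge1/m$. For $x\in\cL\setminus\{0\}$ we obtain the
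implication
\begin{equation}\label{eq:short}
|x_1+Ux_3|\le X_1,\ \ |x_2|\le X_2,\ \ |x_3|\le X_3
\quad\Longrightarrow\quad\beta(q)\gtrsim\frac1{X_1X_2X_3}.
\end{equation}
Indeed, $E'x$ is negligible, so the corresponding $k\in\La$ satisfies
$|k_a|\le3|\Theta'_{aa}|X_a$, and these three bounds are larger than one.

\begin{prop}\label{prop:shear}
In this situation, let $o$ be uniform on a translate of $\cS'$ by at most
$3\sqrt m$, and let $o$, $(i,j)$ and $\La$ be independent. Let $Y$ be a random
variable that determines $\cL$, a number $\tau$, and an event $\cE$ on which
$0<\tau_0\le|\tau|\le1$. Denote by $G$ the conditional law of $U$ given $Y$. Then,
for $1\le\lambda\le\sqrt m$,
\[
\P(\cE)\,\lesssim\,m^{2\kappa}\lambda^{-(\alpha-1)/2}
\,+\,\frac{\lambda^3}{\tau_0}\,\E\bigl[1_\cE\,\cD(G,G+\tau)\bigr].
\]
\end{prop}

\begin{proof}
Put $X=\lambda^{-1/3}$ and $\lambda_0=\lambda^{(\alpha-1)/2}\le\sqrt\lambda$. We
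condition on a value of $Y$ in $\cE$ and define
\[
\mathcal Z=\{-x_1/x_3\colon\ x\in\cL,\ |x_2|\le X,\ 0<|x_3|\le X\}.
\]
Let $\varphi\colon\R\to[0,1]$ be a $1$-Lipschitz function that equals $1$ at distance
at most $1$ from $\mathcal Z$ and vanishes at distance at least $2$. If
$\varphi(U)>0$, then~\eqref{eq:short} with the bounds $(2X,X,X)$ gives
$\beta(q)\gtrsim\lambda$.

By Minkowski's theorem there is $x\in\cL\setminus\{0\}$ with
$|x_1+Ux_3|\le X^{-2}$ and $|x_2|,|x_3|\le X$. If $|x_3|\le X/\lambda_0$,
then~\eqref{eq:short} gives $\beta(q)\gtrsim\lambda_0$. Otherwise $U$ has distance at
most $\lambda_0\lambda$ from $\mathcal Z$. In that case, with
$K=\lceil(\lambda_0\lambda+1)/|\tau|\rceil$, we have $\varphi(U+k\tau)=1$ for at least
$1/|\tau|$ integers $|k|\le K$, and so
\[
\frac1{2K+1}\sum_{|k|\le K}\varphi(U+k\tau)\,\gtrsim\,\frac1{\lambda_0\lambda}.
\]
The conditional expectation of the left side differs from that of $\varphi(U)$ by
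at most $K\,\cD(G,G+\tau)$. Therefore
\[
1\,\lesssim\,\P(\beta(q)\gtrsim\lambda_0\mid Y)
+\lambda_0\lambda\,\P(\beta(q)\gtrsim\lambda\mid Y)
+\frac{(\lambda_0\lambda)^2}{\tau_0}\,\cD(G,G+\tau).
\]
We integrate over $\cE$ and apply~\eqref{eq:tail}. It remains to note that
$\lambda_0^{-\alpha}\le\lambda_0^{-1}=\lambda_0\lambda^{1-\alpha}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}

Take $B$ from Lemma~\ref{lem:indep}. The six pairs $ab$ form two cycles. By
Lemma~\ref{lem:sum} we may assume, after exchanging two coordinates if necessary,
that
\[
A_{12}(B)+A_{23}(B)+A_{31}(B)\,\succeq\,\ell.
\]
Let $T=\{o,o-Bv_1,o+Bv_3\}$ with $o$ uniform in $\cS'$, and put
\[
w=\lceil\log m\rceil,\qquad\delta=m^{-(\alpha-1)/400}.
\]
For a wall $ab$ of $T$, let $\psi_{ab}(i)$ be the entropy of the conditional law of
$[\xi_{ab}]_{i+1}$ given the observed values of $W$ and $[\xi_{ab}]_i$. This is a
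random variable with values in $[0,1]$. Let $\Psi_{ab}$ be its mean over
$0\le i<\ell-w$, and let $\Sigma=\Psi_{12}+\Psi_{23}+\Psi_{31}$. Since the $\xi_{ab}$
are moderate, Lemma~\ref{lem:digits} and the chain rule give
\[
\E\Sigma\,\ge\,1-O(w/\ell)\,\ge\,1-\delta.
\]
If the product of any two of the three variables $\Psi_{ab}$ has expectation less
than $\delta$, then
\[
\sum_{ab}\E\bigl[\Psi_{ab}(1-\Psi_{ab})\bigr]
\,\le\,\E\Sigma-(\E\Sigma)^2+6\delta\,\le\,7\delta.
\]
After a cyclic permutation, which replaces $o$ by another corner of $T$, we are
therefore in one of the following cases:
\begin{enumerate}
\item[(I)] $\E[\Psi_{12}\Psi_{23}]\ge\delta$;
\item[(II)] $\E\Psi_{12}\ge1/4$ and $\E[\Psi_{12}(1-\Psi_{12})]\le7\delta$.
\end{enumerate}
In both cases, let $i$ and $j$ be uniform in $\{0,\dots,\ell-w-1\}$, independent of
each other and of $(\La,W)$.

\medskip\noindent{\bf Case (I).}
Let $Y_0=(W,i,j,[\xi]_i,[\eta]_j)$. Let $\bar\xi$ and $\bar\eta$ be the left endpoints
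of the intervals described by $[\xi]_i$ and $[\eta]_j$, and define
$\tilde\xi,\tilde\eta,U,\cL$ as in Section~\ref{subsec:short}. Put
\[
U'\,=\,U-\tilde\xi\tilde\eta
\,=\,2^{i+j}\bigl(\zeta-\xi\eta+\bar\xi(\eta-\bar\eta)\bigr).
\]
Let $\sigma$ and $\theta$ be $\tilde\xi$ and $\tilde\eta$, rounded down to multiples of
$2^{-w}$. Given $Y_0$, the variable $\sP$ determines $\sigma$, and it determines $U$
up to $2^{-w}$ because $i+j\le2\ell$. Likewise, $\sL$ determines $\theta$, and it
determines $U'$ up to $2^{-w}$. Since $[\xi]_i$ is a function of $\sP$ and $i$, the
chain rule and Lemma~\ref{lem:indep} give
\begin{equation}\label{eq:MI}
\begin{split}
\MI(\theta;\sP\mid Y_0)\,&\le\,\MI\bigl([\eta]_{j+w};\sP\mid W,j,[\eta]_j\bigr)\\
&\le\,\frac w{\ell-w}\,\MI([\eta]_\ell;\sP\mid W)\,\lesssim\,m^{-1/5}.
\end{split}
\end{equation}
The same holds with $(\sigma,\sL,\xi,i)$ in place of $(\theta,\sP,\eta,j)$.

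Let $G_\sigma$ be the law of $U$ given $(Y_0,\sigma)$, and let $G'_\theta$ be the law of
$U'$ given $(Y_0,\theta)$. By~\eqref{eq:MI} and Pinsker's inequality, the law of $U$
given $(Y_0,\sigma,\theta)$ has expected distance $O(m^{-1/10})$ in the metric $\cD$
from both $G_\sigma$ and $G'_\theta+\sigma\theta$. Thus
\begin{equation}\label{eq:corner}
\E\,\cD(G_\sigma,\,G'_\theta+\sigma\theta)\,\lesssim\,m^{-1/10}.
\end{equation}
We also have $\MI(\sigma;\theta\mid Y_0)\lesssim m^{-1/5}$. Hence~\eqref{eq:corner}
remains true if $\sigma$ and $\theta$ are drawn independently from their conditional
laws given $Y_0$.

Given $Y_0$, draw $\sigma'$ from the law of $\sigma$ and $\theta',\theta''$ from the law
of $\theta$, independently of each other and of $\La$. Put
\[
\tau\,=\,(\sigma-\sigma')(\theta'-\theta''),\qquad
Y\,=\,(Y_0,\sigma,\sigma',\theta',\theta'').
\]
The law of $U$ given $Y$ is $G_\sigma$. By~\eqref{eq:corner}, consecutive members of
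the sequence
\[
G_\sigma,\quad G'_{\theta'}+\sigma\theta',\quad
G_{\sigma'}+(\sigma-\sigma')\theta',\quad
G'_{\theta''}+\sigma'\theta''+(\sigma-\sigma')\theta',\quad G_\sigma+\tau
\]
have expected distance $O(m^{-1/10})$. Therefore
\begin{equation}\label{eq:inv}
\E\,\cD(G_\sigma,G_\sigma+\tau)\,\lesssim\,m^{-1/10}.
\end{equation}

It remains to show that $\tau$ is often not too small. Let $\chi_1=4t(1-t)$, where
$t$ is the conditional probability of $\tilde\xi<1/2$ given $(W,i,[\xi]_i)$. Define
$\chi_2$ in the same way for $\eta$ and $j$. Then $\psi_{12}(i)^2\le\chi_1$ and
$\psi_{23}(j)^2\le\chi_2$, and so
\[
\E[\chi_1\chi_2]\,\ge\,\bigl(\E[\psi_{12}(i)\psi_{23}(j)]\bigr)^2
\,=\,\bigl(\E[\Psi_{12}\Psi_{23}]\bigr)^2\,\ge\,\delta^2.
\]
By the bound on the second term in~\eqref{eq:MI} and Pinsker's inequality,
conditioning on all of $Y_0$ changes the two conditional probabilities by
$O(m^{-1/10})$ in expectation. So, with probability at least $\delta^2/5$, the numbers
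$\sigma,\sigma'$ lie in different halves of $[0,1)$, and $\theta',\theta''$ do so too.

Because of the shift $\omega$, each of $\tilde\xi$ and $\tilde\eta$ is uniformly
distributed in $[0,1)$. The probability that $\sigma$ or $\theta'$ lies within
$\delta^2/100$ of $1/2$ is therefore at most $\delta^2/10$. It follows that the event
$\cE=\{|\tau|\ge10^{-4}\delta^4\}$ has probability at least $\delta^2/10$. Now
Proposition~\ref{prop:shear} with $\lambda=m^{1/50}$ and~\eqref{eq:inv} give
\[
\delta^2\,\lesssim\,m^{2\kappa-(\alpha-1)/100}+m^{-1/25}\,\delta^{-4}.
\]
Both terms on the right are $o(\delta^2)$, a contradiction.

\medskip\noindent{\bf Case (II).}
Write $\psi=\psi_{12}$ and $\Psi=\Psi_{12}$, and let $Y=(W,i,[\xi]_i)$. The event
$\cE=\{\psi(i)\ge1/8\}$ is determined by $Y$ and has probability at least $1/8$. The
law of $[\xi]_{i+2w}$ given $Y$ lives on $2^{2w}$ points and has entropy $2w-\Phi$,
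where
\[
\Phi\,=\,\E\Bigl[\,\sum_{i\le i'<i+2w}\bigl(1-\psi(i')\bigr)\Bigm|Y\Bigr].
\]
In the product $\psi(i)(1-\psi(i'))$ we may bound either factor by one before
averaging over $i$. This gives
\[
\E[\psi(i)\Phi]\,\le\,2w\,\E\min\{\Psi,1-\Psi\}+O(w^2/\ell)\,\lesssim\,w\delta.
\]
Let $G$ be the law of $U=2^{i+w}\xi$ given $Y$. By Pinsker's inequality, $G$ has
distance $O(\sqrt\Phi+2^{-w})$ in the metric $\cD$ from the uniform law on an interval
of length $2^w$. Hence
\[
\E\bigl[1_\cE\,\cD(G,G+1)\bigr]\,\lesssim\,\sqrt{w\delta}\,\lesssim\,\delta^{2/5}.
\]

To apply Proposition~\ref{prop:shear} we pass to the midpoint $o'=o+\frac B2v_3$ of
the wall $12$. Replacing $D_o$ by $D_{o'}$ in the definition of $h$ multiplies
$h_{13},h_{23}$ by $2^{-B/2}$ and $h_{31},h_{32}$ by $2^{B/2}$, and it does not change
the other entries. So all off-diagonal entries except $h_{12}$ are now negligible.
After exchanging the coordinates $2$ and $3$, we have a
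representation~\eqref{eq:form} at $o'$ with the matrix $u(0,0,\xi)$. We use the
construction of Section~\ref{subsec:short} with $(i+w,0)$ in place of $(i,j)$ and
with $\bar\xi=\bar\eta=0$. It yields the present variable $U$.
Proposition~\ref{prop:shear} with $\tau=1$ and $\lambda=\delta^{-1/10}$ gives
\[
1\,\lesssim\,m^{2\kappa-(\alpha-1)^2/8000}+\delta^{1/10}.
\]
The right side tends to zero. This contradiction completes the proof. \qed

\section{Lower bounds for smooth functions}

Fix $\alpha\in(1,2]$, and let $\kappa$ be as in Theorem~\ref{thm:core}. We call $N$
\emph{exceptional} if some lattice of index $N$ in $\Z^3$ satisfies~\eqref{eq:good}
with $m=\lceil\log N\rceil$. Summation over $m$ shows that
\begin{equation}\label{eq:exc}
\#\{N\le n\colon N\text{ is exceptional}\}\,\lesssim\,n\,2^{-(\log n)^{3/4}}.
\end{equation}
For $\La\subset\Z^d$ with $d\ge3$ let
$\La_3=\{k\in\Z^3\colon(k,0,\dots,0)\in\La\}$. The index of $\La_3$ divides that of
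$\La$.

\begin{proof}[Proof of Theorem~\ref{thm:ran}]
Let $\alpha=1+\min\{s,1\}$ and $K=(\log n)^{\kappa/2}$. Suppose that
$\Delta(M,{\bf H}^s)^2\le K\,n^{-2s-1}$. We will only use~\eqref{eq:prob} and
$\E N\le n$. Both pass from $\La$ to $\La_3$, so we may assume that $d=3$.

A lattice of index $N_0$ contains the vector $(N_0,0,0)$. Hence~\eqref{eq:prob} gives
\begin{equation}\label{eq:spread}
\P(N=N_0)\,\lesssim\,K/n\qquad\text{for all }N_0\le4n.
\end{equation}
There are $O(x\log^2(2x))$ vectors $k\in\Z^3$ with $\Pi(k)\le x$. Since
$2s-\alpha>-1$, we also obtain from~\eqref{eq:prob} that
\[
\E\bigl[1_{\{N\le4n\}}R_\alpha(\La)\bigr]\,\lesssim\,
K\,n^{\alpha-2s-1}\sum_{\Pi(k)\le4n}\Pi(k)^{2s-\alpha}\,\lesssim\,K\log^2n.
\]
By Markov's inequality and~\eqref{eq:spread}, with probability at least $1/2$ we have
both $\sqrt n\le N\le4n$ and $R_\alpha(\La)\lesssim K\log^2n$. For large $n$, these
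conditions imply that $N$ is exceptional. But by~\eqref{eq:exc} and~\eqref{eq:spread},
$N$ is exceptional with probability $O(K2^{-(\log n)^{3/4}})$, which tends to zero.
This proves the theorem with $\gamma=\kappa/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Part (a) follows from~\eqref{eq:wce} and~\eqref{eq:exc} with $\alpha=\min\{2s,2\}$ and
$\gamma=\kappa/2$.

For (b) take $\alpha=2$, and first let $d=3$. Suppose that $\rho(\La)\ge N/\lambda$ with
$1\le\lambda\le m$. The set $\{\Pi(k)\le N\}$ is covered by the $O(m^2)$ boxes
$\{|k_a|\le2^{p_a+1}\}$ with $p\in\cS$. Cut each box along its longest side into
$O(\lambda)$ pieces, so that $\Pi(k-k')<N/\lambda$ for $k,k'$ in the same piece. Each
piece contains at most one point of $\La$, and so $R_2(\La)\lesssim\lambda^3m^2$. If $N$
is not exceptional, it follows that $\rho(\La)\lesssim N(\log N)^{-1/60000}$.

For general $d$ let $N/r$ be the index of $\La_3$. Then
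$\rho(\La)\le\rho(\La_3)\le N/r$, which suffices if $r>\log N$. Otherwise we apply the
previous bound to $\La_3$. By~\eqref{eq:exc}, almost all $N$ are not of the form $rN'$
with $r\le\log N$ and exceptional $N'$. The bound on $e^{\rm lat}_N$ follows
from~\eqref{eq:wce}.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{thm:ran} tests the method on single exponentials only. The
theorem therefore also holds for the periodic mixed Sobolev spaces based on $L_p$,
$2\le p<\infty$, where the optimal order is again $n^{-s-1/2}$ by~\cite{Ul17}.
\end{rem}

\section{Deterministic rules in arbitrary dimension}

Let $X={\rm SL}_d(\R)/{\rm SL}_d(\Z)$ be the space of lattices of covolume one, and let
$A$ be the group of positive diagonal matrices in ${\rm SL}_d(\R)$. For $x\in X$ let
$\lambda_1(x)$ be the smallest maximum norm of a nonzero vector in $x$. We use the
following result~\cite[Theorem~1.3]{EKL06}.

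\medskip\noindent{\bf Theorem (Einsiedler, Katok, Lindenstrauss).}
Let $d\ge3$, and let $\nu$ be an $A$-invariant and ergodic probability measure on $X$.
If some one-parameter subgroup of $A$ acts with positive entropy, then $\nu$ is the
$L$-invariant measure on a closed orbit of a closed connected group $L\supset A$.

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
Put $\alpha=2s$ and suppose that the theorem is false. By~\eqref{eq:wce} there are
$\delta>0$ and infinitely many $m$ such that at least $2^{\delta m}$ integers
$N\in(2^{m-1},2^m]$ are the index of a lattice with $R_\alpha(\La)\lesssim m^{d-1}$.
Choose one lattice for each such $N$, and let $\La$ be uniform on them. Let $p$ be
independent of $\La$ and uniform on the real simplex
\[
\cS''=\Bigl\{p\in\R^d\colon\ \min_ap_a\ge\sqrt m,\ \ \sum_ap_a=m\Bigr\},
\]
and let $\mu_m$ be the law of $x_p=(2^m/N)^{1/d}D_p^{-1}\La\in X$.

\emph{Step 1: the limit measure.}
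Let $2^{-\sqrt m}\le t\le1/2$. If $\lambda_1(x_p)\le t$, then some
$k\in\La\setminus\{0\}$ satisfies $\max\{1,|k_a|\}\le t2^{p_a}$ for all $a$, and hence
$\Pi(k)\le t^d2^m\le N$. In particular, we always have $\lambda_1(x_p)\ge m^{-O(1)}$.
For a given $k$, the points $p$ with this property have volume
\[
\lesssim\,\log^{d-1}\bigl(t^d2^m/\Pi(k)\bigr)
\,\lesssim\,\bigl(t^dN/\Pi(k)\bigr)^\alpha.
\]
Summation over $k$ gives
\begin{equation}\label{eq:cusp}
\mu_m(\lambda_1<t)\,\lesssim\,t^{d\alpha}\qquad\text{for all }t>0.
\end{equation}
By Mahler's criterion the measures $\mu_m$ are tight, so a subsequence converges
weakly to a probability measure $\mu$. This measure satisfies~\eqref{eq:cusp}. It is
$A$-invariant, because a fixed translation moves only a vanishing fraction of $\cS''$
out of $\cS''$.

\emph{Step 2: positive entropy.}
Choose a basis $g(x)$ of each $x\in X$ such that $g$ is continuous at $\mu$-almost every
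point and $\|g(x)^{\pm1}\|\lesssim\lambda_1(x)^{-O(1)}$. For this, take a locally finite
cover of $X$ by small open sets with $\mu$-null boundaries, each carrying a continuous
choice of a nearly reduced basis, and make these sets disjoint.

Let $u_a=e_{a+1}-e_a$, where $e_a$ are the unit vectors and indices are taken modulo
$d$, and let $T_ax=D_{-u_a}x$. For a positive integer $\ell$ consider the integer matrix
\[
r_{a,\ell}(x)\,=\,g(x)^{-1}D_{\ell u_a}\,g(T_a^\ell x).
\]
The matrices $g_p=(N/2^m)^{1/d}D_p\,g(x_p)$ are bases of $\La$, and
$g_p^{-1}g_{p+\ell u_a}=r_{a,\ell}(x_p)$. As in Lemma~\ref{lem:sum}, row $a$ of $g_p$ is
determined by $O(\sqrt m+\ell)$ bits together with the matrices $r_{a,\ell}(x_q)$ at the
at most $m/\ell+1$ points $q=p+j\ell u_a\in\cS''$, $j\ge0$. We average over $p$ and use
the concavity of entropy. This yields
\[
\delta m\,\le\,H(N)\,\le\,\Bigl(\frac m\ell+1\Bigr)\sum_{a=1}^dH_{\mu_m}(r_{a,\ell})
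\,+\,O(\sqrt m+\ell).
\]
Fix $\ell$. Along the subsequence, the law of $r_{a,\ell}$ under $\mu_m$ converges to
its law under $\mu$. By~\eqref{eq:cusp}, some positive moment of $\|r_{a,\ell}\|$ is
bounded uniformly in $m$. So the entropies are finite and converge, and
$\sum_aH_\mu(r_{a,\ell})\ge\delta\ell$. Since $r_{a,\ell}$ is the product of the matrices
$r_{a,1}\circ T_a^j$, $0\le j<\ell$, it follows for $\ell\to\infty$ that some $T_a$ has
positive entropy with respect to $\mu$.

\emph{Step 3: the contradiction.}
Fix $\alpha'\in(1,\alpha)$. By Step~2 and~\eqref{eq:cusp}, there is an $A$-ergodic
component $\nu$ of $\mu$ for which some $T_a$ has positive entropy and
$\int\lambda_1^{-d\alpha'}{\rm d}\nu<\infty$. The group $L$ from the theorem above is
larger than $A$, since $A$ acts with zero entropy on an $A$-orbit of finite volume. The
Lie algebra of $L$ is normalized by $A$, and therefore contains a matrix unit $E_{bc}$
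with $b\ne c$. Thus $\nu$ is invariant under all shears $1+\xi E_{bc}$, $\xi\in\R$.

For some $K\ge1$, the lattices that contain a vector $y$ with $|y|_\infty\le K$ and
$|y_c|\ge1/K$ have positive $\nu$-measure. For such a $y$ and $t\le1$, we have
$|y_b+\xi y_c|\le Kt^d$ for all $\xi$ in a subinterval of $[-K^2-1,K^2+1]$ of length
$2t^d$. Consider the element of $A$ that multiplies coordinate $b$ by $t^{1-d}$ and all
other coordinates by $t$. It maps the sheared vector to a vector of norm at most $Kt$.
By the invariance of $\nu$ and Fubini's theorem, $\nu(\lambda_1\le Kt)$ is at least a
positive constant times $t^d$. This contradicts
$\int\lambda_1^{-d\alpha'}{\rm d}\nu<\infty$.
\end{proof}

\begin{rem}
Three questions are not settled here. First, Theorems~\ref{thm:det} and~\ref{thm:soft}
say nothing about a prescribed sparse sequence of $N$, such as the powers of two. A
sparse sequence of optimal lattice rules for $d\ge3$ is thus not excluded, although by
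Theorem~\ref{thm:soft} it can have only $n^{o(1)}$ members up to $n$. Second, our
exponents are small, and the true power of the logarithm is unknown. Third, we do not
decide whether the order $n^{-s-1/2}$ can be attained by randomized lattice rules for
$d=2$.
\end{rem}

\end{document}
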